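\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\geu}{g_{\mathrm{eucl}}}
\newcommand{\Acc}{\mathcal A}
\newcommand{\inj}{\operatorname{inj}}

\begin{document}
\title{Embedded surfaces approximating any Anosov metric: a Nash--Kuiper theorem with control of conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a closed orientable Riemannian surface with a short embedding into $\R^3$. We show that the embedding can be approximated by smooth, almost isometric embeddings for which the bottom of the index form along geodesics decreases by an arbitrarily small amount. As a consequence, every metric with Anosov geodesic flow is a uniform limit of Anosov metrics induced by smooth embeddings into $\R^3$. As another application, the unit ball contains smooth spheres of arbitrarily large injectivity radius. The main step is to smooth the vertex of an arbitrary intrinsically flat cone with almost no focusing of geodesics.
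\end{abstract}

\section{Introduction}

\subsection{Anosov metrics in Euclidean space}

Negative curvature is the usual source of Anosov geodesic flows, and no closed surface of $\R^3$ is negatively curved. Herman asked whether such a surface can be Anosov all the same. Donnay and Pugh~\cite{DP} gave examples, made of two large spheres joined by many tubes. Donnay and Visscher found a second proof~\cite{DV18}, and recently an explicit example, of genus $17{,}288{,}843{,}803$~\cite{DV26}. Kourganoff~\cite{Kou} reached every genus at least $11$ in the sphere $\mathbb S^3$ by flattening a surface onto a spherical billiard. He also proved that this flattening always creates conjugate points in $\R^3$.

All these examples consist of two parallel sheets joined by necks. They leave open the general question: \emph{which} Anosov metrics can be seen in $\R^3$? We answer it in the uniform topology, where there turns out to be no restriction. Surfaces are assumed connected, and an embedding $f_0\colon (M,g)\to\R^3$ is called \emph{short} if $f_0^*\geu\le g$.

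\begin{thm}\label{thmAnosov}
Let $(M,g)$ be a closed orientable surface with Anosov geodesic flow, and let $f_0\colon M\to\R^3$ be a smooth short embedding. For every $\eps>0$ there is a smooth embedding $f\colon M\to\R^3$ such that
\begin{equation}\label{eqClose}
\sup_M|f-f_0|<\eps,\qquad (1-\eps)\,g\le f^*\geu\le(1+\eps)\,g,
\end{equation}
and the geodesic flow of $f^*\geu$ is Anosov.
\end{thm}

Thus the area and the marked length spectrum of any hyperbolic surface are realized, up to a factor as close to $1$ as one wishes, by a smooth Anosov surface of $\R^3$. Every embedding is short for a large multiple of a hyperbolic metric. Hence every closed surface of genus at least $2$ in $\R^3$ becomes Anosov after an arbitrarily small displacement, with no handle added. Since the Anosov property is open, small copies of the resulting surfaces are Anosov in any Riemannian $3$-manifold, including $\mathbb S^3$.

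The approximation of the metric cannot be improved to the $C^2$ topology, in which negative curvature is an open condition.

\subsection{The Nash--Kuiper theorem and conjugate points}

Smooth embeddings satisfying~\eqref{eqClose} alone are provided by the theorem of Nash and Kuiper~\cite{Nash,Kuiper}. Their corrugations have very large curvature of both signs, and a geodesic running along a corrugation may have conjugate points after a very short time. The content of this paper is that conjugate points can be controlled. This holds for every metric, so it also says something about spheres and tori.

\begin{thm}\label{thmInj}
Let $(M,g)$ be any closed orientable surface and $f_0$ a smooth short embedding into $\R^3$. For every $\eps>0$ there is a smooth embedding $f$ satisfying~\eqref{eqClose} and $\inj(f^*\geu)\ge\inj(g)-\eps$. In particular, the unit ball of $\R^3$ contains smooth closed surfaces of any given genus with arbitrarily large injectivity radius.
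\end{thm}

Each of these surfaces has a point where $K\ge1$, so the conclusion cannot come from a pointwise bound on the curvature.

\subsection{Approximation by flat cones}

We first fold the surface into a polyhedron, with a variant of the construction of Burago and Zalgaller~\cite{BZ} (see also~\cite{LT}). We then move the curvature from the vertices to the edges and faces, where every geodesic meets the right amount of it on average. What remains are conical points of angle exactly $2\pi$, like those of crumpled paper. They are invisible in the intrinsic metric, but smoothing them naively creates a great deal of positive curvature.

We smooth such a cone by deforming its cross-section very slowly with the logarithm of the radius. Slow deformations of cross-sections are a familiar tool in the construction of negatively curved metrics~\cite{Ont}. Here the deformation has to lengthen every arc of length $\pi$, while the total length may hardly change. We achieve this by running small waves along the cross-section. They transport length along the curve, much as waves propel Taylor's swimming sheet~\cite{Taylor}.

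\section{Main results}

Geodesics have unit speed throughout. For a closed Riemannian surface $S$ with curvature $K$, and for $T>0$, define
\[
\lambda_T(S)=\inf\left\{\int_0^T \big(J'^2-K(\gamma)J^2\big)\,dt\right\},
\]
where $\gamma$ ranges over all geodesics and $J$ over the functions of $H^1_0([0,T])$ with $\int J^2=1$. If $\lambda_T>0$, the conjugate radius is at least $T$. If the conjugate radius exceeds $T$, then $\lambda_T>0$. Both theorems of the introduction follow from our main theorem:

\begin{thm}\label{thmMain}
Let $(M,g)$ be a closed orientable surface and $f_0\colon M\to\R^3$ a smooth short embedding. For all $\eps,T>0$ there is a smooth embedding $f$ satisfying~\eqref{eqClose} and
\[
\lambda_T(f^*\geu)\ge\lambda_T(g)-\eps .
\]
\end{thm}

The proof goes through an intermediate class of surfaces. By a \emph{curve} we mean a smooth simple closed curve in the unit sphere $\mathbb S^2$.

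\begin{definition}
A \emph{surface with flat vertices} is a closed topological surface in $\R^3$ which is smooth outside finitely many points, and coincides near each of them with a translate of the cone over a curve of length $2\pi$.
\end{definition}

Such a cone is isometric to the plane. A surface with flat vertices is therefore, intrinsically, a smooth Riemannian surface.

\begin{thm}\label{thmFold}
Under the assumptions of Theorem~\ref{thmMain}, there are a surface $\Sigma$ with flat vertices and a $(1+\eps)$-bi-Lipschitz homeomorphism $h\colon(M,g)\to\Sigma$ such that $\sup|h-f_0|<\eps$ and $\lambda_T(\Sigma)\ge\lambda_T(g)-\eps$.
\end{thm}

\begin{thm}\label{thmCone}
Let $\Gamma$ be a curve of length $2\pi$ and $\mathcal C=\{rx : 0\le r\le1,\ x\in\Gamma\}$. For every $\theta>0$ there is a smooth disk $\Delta$, embedded in the unit ball and equal to $\mathcal C$ near the unit sphere, such that:
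\begin{enumerate}
\item there is a $(1+\theta)$-bi-Lipschitz homeomorphism $\mathcal C\to\Delta$ which is the identity near the boundary;
\item every maximal geodesic segment of $\Delta$ has finite length, and along it
\[
\int KJ^2\le\theta\int(J'^2+J^2)\qquad\text{for all }J\in H^1 .
\]
\end{enumerate}
\end{thm}

No boundary condition is imposed on $J$ in the last inequality. This will allow us to add up the inequalities over any number of vertices.

\paragraph{Structure of the paper.} Section~\ref{sectIndex} collects three lemmas on $\lambda_T$ and on limits of geodesics. In Section~\ref{sectCurves} we construct the deformations of spherical curves, and in Section~\ref{sectVertex} we use them to prove Theorem~\ref{thmCone}. The surface of Theorem~\ref{thmFold} is built in Section~\ref{sectFold}, and its geodesics are studied in Section~\ref{sectAverage}. Theorem~\ref{thmMain} is proved in Section~\ref{sectEnd}, and Theorems~\ref{thmAnosov} and~\ref{thmInj} in Section~\ref{sectApplications}.

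\section{The index form}\label{sectIndex}

We write $Q(J)=\int J'^2-KJ^2$ for the index form along a geodesic. Two classical facts will be used. If the geodesic flow of a closed surface is Anosov, its stable and unstable bundles are transverse to the vertical~\cite{Kli}. Conversely, if a closed surface has no conjugate points and no nonzero orthogonal Jacobi field bounded on $\R$, its geodesic flow is Anosov~\cite{Ebe}. The next lemma is a finite-time form of the known characterization by uniform positivity of the index form (compare~\cite{CI}).

\begin{lemma}\label{lemmaCriterion}
If the geodesic flow is Anosov, then $\inf_T\lambda_T>0$. If $\lambda_T>\pi^2/T^2$ for some $T$, then the geodesic flow is Anosov.
\end{lemma}
\begin{proof}
In the Anosov case, the two bundles give continuous functions $u^s\ne u^u$ on the unit tangent bundle which solve the Riccati equation $u'+u^2+K=0$ along orbits. With $U=(u^s+u^u)/2$, an integration by parts gives
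\[
Q(J)=\int(J'-UJ)^2+\frac14\int(u^u-u^s)^2J^2 .
\]
This proves the first statement.

For the second, let $\chi_k(t)=\cos(\pi t/T-k\pi/2)$ for $|t-kT/2|\le T/2$, and $\chi_k=0$ elsewhere. Then $\sum\chi_k^2=1$ and $\sum\chi_k'^2=\pi^2/T^2$. For compactly supported $J$,
\[
Q(J)=\sum_kQ(\chi_kJ)-\frac{\pi^2}{T^2}\int J^2\ge c\int J^2,\qquad c=\lambda_T-\frac{\pi^2}{T^2}>0 .
\]
So there are no conjugate points. Let $J$ be a bounded Jacobi field, and let $\chi$ be piecewise affine, equal to $1$ on $[-L,L]$ and to $0$ outside $[-2L,2L]$. Then $c\int_{-L}^LJ^2\le Q(\chi J)=\int\chi'^2J^2=O(1/L)$. Hence $J=0$.
\end{proof}

In the next two lemmas, $S$ and $S_n$ are closed Riemannian surfaces, with curvatures $K$ and $K_n$. We are given homeomorphisms $h_n\colon S\to S_n$ whose bi-Lipschitz constants tend to $1$, and we use them to regard paths in $S_n$ as paths in $S$.

\begin{lemma}\label{lemmaLimit}
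Assume that the conjugate radii of the $S_n$ are at least $c>0$. Then their injectivity radii are bounded away from $0$. Moreover, every sequence of geodesics $\gamma_n$ of $S_n$ has a subsequence converging locally uniformly to a geodesic of $S$.
\end{lemma}
\begin{proof}
By Klingenberg's lemma, the injectivity radius is the minimum of the conjugate radius and of half the length of a shortest closed geodesic. A very short closed geodesic of $S_n$, based at $p$, can be contracted through very short loops based at $p$, because this is true of short loops in $S$. These loops lift to $T_pS_n$ through $\exp_p$, and by continuity all the lifts are closed. But a geodesic lifts to a segment, a contradiction.

Hence the $\gamma_n$ minimize length on intervals of a fixed size, and so does any limit given by the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}\label{lemmaSemi}
Assume that there are numbers $\theta_n\to0$, a constant $C$ and continuous functions $k_n\le C$ on $S_n$ with the following properties.
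\begin{enumerate}
\item Along every geodesic of $S_n$, $\int K_nJ^2\le\theta_n\int J'^2+\int k_nJ^2$ for all compactly supported $J$.
\item If geodesics $\gamma_n$ converge, along a subsequence, to a geodesic $\gamma$ of $S$, and if $\varphi\ge0$ is continuous with compact support, then along this subsequence
\[
\limsup\int k_n(\gamma_n)\,\varphi\le\int K(\gamma)\,\varphi .
\]
\end{enumerate}
Then $\liminf\lambda_T(S_n)\ge\lambda_T(S)$ for all $T$.
\end{lemma}
\begin{proof}
Property 1 bounds the conjugate radii from below, so Lemma~\ref{lemmaLimit} applies. Pass to a subsequence realizing the lower limit, which we may assume finite, and let $(\gamma_n,J_n)$ almost realize $\lambda_T(S_n)$. We have
\[
Q(J_n)\ge(1-\theta_n)\int J_n'^2-C+\int(C-k_n)J_n^2 .
\]
So $J_n$ is bounded in $H^1$. We may assume that $J_n\to J$ weakly in $H^1$ and uniformly, and that $\gamma_n\to\gamma$. For $\eta>0$ and large $n$ we have $J_n^2\ge(J^2-\eta)_+$. Apply property 2 to this last function and let $\eta\to0$. We obtain $\liminf Q(J_n)\ge Q(J)\ge\lambda_T(S)$.
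\end{proof}

\section{Expanding a curve in the sphere}\label{sectCurves}

Curves are given the $C^\infty$ topology, and paths of curves are smooth. Let $\Gamma_t$ be a path of curves, with unit normal $\nu$ in $\mathbb S^2$ and geodesic curvature $\kappa$. The \emph{stretching} of the path is the function $k=-\langle\partial_t\Gamma,\nu\rangle\kappa$. The \emph{expansion} of an arc is $E=\int k\,ds$. This is the rate of change of its length when its ends move orthogonally to the curve. In any parametrization,
\begin{equation}\label{eqE}
E[x_1,x_2]=\int_{x_1}^{x_2}\partial_t|\partial_x\Gamma|\,dx-\left[\frac{\langle\partial_t\Gamma,\partial_x\Gamma\rangle}{|\partial_x\Gamma|}\right]_{x_1}^{x_2}.
\end{equation}

\begin{definition}
A path of curves of length at least $2\pi$ is \emph{expanding} if, at every time, every arc of length $\pi$ has positive expansion.
\end{definition}

Averaging over the arcs shows that the total length increases along an expanding path. The condition on expansions is open, and at a given curve it defines a convex cone of velocities. Expanding paths can therefore be concatenated, by smoothing the corner.

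Let $\Gamma^{a,b}$ be the radial projection to $\mathbb S^2$ of $\phi\mapsto(\cos\phi,\sin\phi,a(\cos2\phi+b))$. The curves $\Gamma^{a,0}$, $a>0$, and their rotations will be called \emph{saddle curves}. The stretching of the path $a\mapsto\Gamma^{a,0}$ is a positive multiple of $\cos^22\phi$, so this path is expanding.

A curve is \emph{accessible} if it is the end of an expanding path which starts at a saddle curve. We denote by $\Acc$ the set of accessible curves and by $\overline\Acc$ its closure. By openness, an expanding path which starts in $\overline\Acc$ ends in $\Acc$.

\begin{prop}\label{propAccess}
Every curve of length $2\pi$ belongs to $\overline\Acc$.
\end{prop}

Great circles are limits of saddle curves. For the other curves, the proposition is the combination of the three lemmas below.

\begin{lemma}
Some curve of length $2\pi$, which is not a great circle, belongs to $\overline\Acc$.
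\end{lemma}
\begin{proof}
For small $a$ and $0\le b\le2$, the length of $\Gamma^{a,b}$ is $L=2\pi+a^2H(a,b)$, where $H$ is smooth, even in $a$, and $H(0,b)=\frac\pi2(3-2b^2)$. Along a path in this family, $|k|\le Ca(|\dot a|+a|\dot b|)$. The curves are invariant under a half-turn, so each arc of length $L/2$ has expansion $\dot L/2$. The path is therefore expanding as soon as $L>2\pi$ and
\begin{equation}\label{eqSym}
\frac{d}{dt}\log(L-2\pi)>\max|k| .
\end{equation}
Fix a small $a_0>0$. For small $\mu>0$, follow the level set $aH(a,b)e^{-b}=\mu$ from its point with $b=0$ until $a=a_0$. Where $H\ge0$, the function $H-\partial_bH$ is bounded below by a positive constant. So $b$ is a function of $a$ along the level set, and
\[
\frac{db}{d\log a}=\frac{H+a\,\partial_aH}{H-\partial_bH}\ge-Ca^2 .
\]
This derivative is positive near $b=0$, and $H>0$ forces $b<2$. Since $L-2\pi=\mu ae^b$, we get
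\[
d\log(L-2\pi)=d\log a+db\ge\tfrac12(d\log a+|db|).
\]
This gives~\eqref{eqSym} if $a_0$ is small enough. As $\mu\to0$, the end of the path converges to a curve $\Gamma^{a_0,b_0}$ of length $2\pi$.
\end{proof}

\begin{lemma}
Any two curves of length $2\pi$ which are not great circles are joined by a path of such curves.
\end{lemma}
\begin{proof}
Such a curve lies in an open hemisphere. Indeed, let $p$ and $q$ cut it into halves. Each of its points satisfies $d(x,p)+d(x,q)\le\pi$, hence $\langle x,p+q\rangle\ge0$. In case of equality one half is a geodesic, so $q=-p$, the other half is a geodesic too, and the curve is a great circle.

Multiplying the distance to the center of the hemisphere by a factor less than $1$ shortens the curve, at a nonzero rate. Two very small curves are isotopic through very small curves. We thus obtain a path $c_t$ between the given curves $c_0$ and $c_1$, defined slightly beyond $[0,1]$, with each $c_t$ in an open hemisphere. Its length is less than $2\pi$ exactly for $0<t<1$, and has nonzero derivative at $0$ and $1$.

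Parametrize $c_t$ by $x\in\R/2\pi\Z$. For an integer $N$, let $L_N(t,a)$ be the length of the normal graph of $\frac aN\sin Nx$ over $c_t$. As $N\to\infty$, it converges in $C^1$ on compact sets to
\[
L_\infty(t,a)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\sqrt{|\partial_xc_t|^2+a^2\cos^2y}\;dy\,dx .
\]
This function increases to infinity with $|a|$, and $\partial_aL_\infty\neq0$ for $a\ne0$. So $\{L_\infty=2\pi\}$ is a regular level set and a single circle. For large $N$ the same holds for $L_N$, in a fixed rectangle around this circle, and the level set of $L_N$ contains $(0,0)$ and $(1,0)$. The corresponding graphs are simple and lie in open hemispheres.
\end{proof}

\begin{lemma}\label{lemmaPump}
Let $\gamma_t$, $t\in[0,1]$, be a path of curves of length $2\pi$, none of which is a great circle. If $\gamma_0\in\overline\Acc$, then $\gamma_1\in\overline\Acc$.
\end{lemma}
\begin{proof}
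We may assume that the path is constant near $t=0$ and $t=1$. Parametrize $\gamma_t$ by arc length $x\in\R/2\pi\Z$, and let $F(x,t)$ be the expansion of the arc $[x,x+\pi]$. The total length is constant, so
\[
F(x+\pi,t)=-F(x,t).
\]
No half of $\gamma_t$ is a geodesic, so $\int_x^{x+\pi}\kappa^2\ge b$ for some constant $b>0$. We will inflate the curves slightly, and then cancel $F$ with small waves.

\emph{Step 1: inflation.} Let $u(t)=u_0e^{\Lambda t}$, where $\Lambda$ is large and $u_0>0$ is then taken small; in particular $\Lambda u\le1$. The constants denoted by $C$ in this proof depend neither on $\Lambda$ nor on $u_0$. Let $c_t$ be the radial projection of $\gamma_t-u\kappa\nu$, reparametrized with constant speed $v(t)$. Then $v=1+\frac u{2\pi}\int\kappa^2+O(u^2)$, so the number $\sigma(t)=\pi-\pi/v$ satisfies $0<\sigma\le Cu$. For $|x_2-x_1-\pi|\le2\sigma$, the expansion along this path satisfies
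\begin{equation}\label{eqInflate}
E_c[x_1,x_2]\ge F(x_1,t)+b\Lambda u-Cu .
\end{equation}

\emph{Step 2: the waves.} Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Put $D=\chi(F/u_0)^2F$. Then $\sqrt D$ is smooth, with compact support in $U=\{F>0\}$, and
\[
|D-F_+|\le u_0,\qquad|\partial_xD|\le C .
\]
The open subset $U$ of the cylinder $\R/2\pi\Z\times(0,1)$ is disjoint from its translate by $\pi$. A simple loop going around the cylinder always meets its translate, since both have the same range of $t$. So $U$ contains no loop going around the cylinder, and $x$ has a continuous real-valued branch on $U$.

Let $N$ be a large integer, and define on $U$
\[
\delta=N^{-2/3},\qquad\omega=\frac\pi\sigma,\qquad a=\sqrt{\frac{2vD}\omega},\qquad\Phi=N(\omega x-\delta^{-2}t).
\]
For $(x,t)\in U$, put
\[
w(x,t)=\frac\delta N\,a\sin\Phi,\qquad w(x+\pi,t)=\frac\delta{N^2}\,B\sin(N^2x),\qquad B=\omega a\sqrt{2-\cos2\Phi},
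\]
where $a$, $\Phi$ and $B$ are evaluated at $(x,t)$. Put $w=0$ elsewhere. Let $X_t$ be the normal graph $\cos w\,c_t+\sin w\,\nu$, where $\nu$ and $\kappa$ now refer to $c_t$. For large $N$ this is a path of simple curves from $c_0$ to $c_1$.

\emph{Step 3: the effect of the waves.} From now on $O$ and $o$ refer to $N\to\infty$, everything else being fixed. Note that $N\delta\to\infty$ and $N\delta^2\to0$, and that
\[
w=O(\delta/N),\qquad w_x=O(\delta),\qquad w_t=O(1/\delta),\qquad w_{xt}=O(N/\delta).
\]
We have $|\partial_xX|^2=j^2+w_x^2$ with $j=v(\cos w-\kappa\sin w)$. Hence $|\partial_xX|=v+O(\delta^2)$, and
\begin{align*}
\partial_t|\partial_xX|&=\dot v-v\kappa w_t+w_xw_{xt}/v+o(1),\\
\langle\partial_tX,\partial_xX\rangle&=\langle\partial_tc,\partial_xc\rangle+w_tw_x+o(1).
\end{align*}
On $U$ we have $w_t=-\delta^{-1}a\cos\Phi+O(\delta)$, and elsewhere $w_t=O(1/(N\delta))$. So the integral of $\kappa w_t$ over any arc is $o(1)$. By~\eqref{eqE} and an integration by parts,
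\begin{equation}\label{eqWaves}
E_X[x_1,x_2]=E_c[x_1,x_2]-\frac1v\int_{x_1}^{x_2}w_tw_{xx}\,dx+o(1).
\end{equation}

On $U$, we have $w_{xx}=-N\delta\omega^2a\sin\Phi+2\delta\omega a_x\cos\Phi+O(\delta/N)$, so that
\[
-w_tw_{xx}=-\tfrac N2\omega^2a^2\sin2\Phi+\omega aa_x(1+\cos2\Phi)+o(1).
\]
Up to a uniformly small error, a primitive of this function is
\[
\tfrac\omega2a^2+\tfrac\omega4a^2\cos2\Phi=v\big(D+\tfrac12D\cos2\Phi\big).
\]

On the translate of $U$, we use $\partial_x^iB=O(N^i)$ and $\partial_x^iB_t=O(N^{i+1}\delta^{-2})$ to find
\[
-w_tw_{xx}=\frac{\delta^2}4(B^2)_t\big(1-\cos(2N^2x)\big)-\frac{\delta^2}{N^2}B_tB_x\sin(2N^2x)+O(1/N).
\]
The terms of frequency $2N^2$ have primitives of size $O(1/N)$, by at most two integrations by parts. The remaining term is $\frac{\delta^2}4(B^2)_t=-\frac N2\omega^2a^2\sin2\Phi+o(1)$. Up to a small error, its primitive is $\frac v2D\cos2\Phi$.

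So the two waves produce the same oscillation, and only the first produces the term $D$. Extend $D\cos2\Phi$ by zero outside $U$, and let
\[
G(x,t)=\tfrac12(D\cos2\Phi)(x,t)+\tfrac12(D\cos2\Phi)(x-\pi,t).
\]
This function is $\pi$-periodic in $x$, and~\eqref{eqWaves} becomes
\begin{equation}\label{eqTotal}
E_X[x_1,x_2]=E_c[x_1,x_2]+\big[D+G\big]_{x_1}^{x_2}+o(1).
\end{equation}

\emph{Step 4: conclusion.} If the arc $[x_1,x_2]$ of $X_t$ has length $\pi$, then $x_2=x_1+\pi-\sigma+O(\delta^2)$. Since $F_+(x+\pi,t)-F_+(x,t)=-F(x,t)$, we get
\[
[D]_{x_1}^{x_2}\ge-F(x_1,t)-Cu-o(1).
\]
To estimate $[G]_{x_1}^{x_2}$, we compare $D\cos2\Phi$ at two points $x$ and $x-\sigma+O(\delta^2)$. If the segment between them lies in $U$, then $2\Phi$ changes by $-2\pi N+o(1)$, thanks to the choice of $\omega$. Otherwise $D\le C\sigma$ at both points. In both cases the two values differ by at most $Cu+o(1)$. With~\eqref{eqInflate} and~\eqref{eqTotal}, this gives
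\[
E_X[x_1,x_2]\ge(b\Lambda-C)u-o(1).
\]
Choose $\Lambda$ so that $b\Lambda>C$, then $u_0$, and finally $N$. The path $X_t$ is expanding.

For small $u_0$, the projections of $\gamma_0-u\kappa\nu$, $0\le u\le u_0$, form an expanding path from $\gamma_0$ to $c_0$. Hence $c_0$ and $c_1$ are accessible. As $u_0\to0$, the curve $c_1$ tends to $\gamma_1$.
\end{proof}

\section{The dynamics near a smoothed vertex}\label{sectVertex}

In this section we prove Theorem~\ref{thmCone}. Given $\theta\in(0,1)$, we choose, in this order, an accessible curve $\Gamma'$ very close to $\Gamma$ (Proposition~\ref{propAccess}), a small number $a>0$, and a very small number $\eps>0$. Constants do not depend on $\eps$. We build the disk at a large scale and shrink it at the end.

After a rotation, there is an expanding path $\Gamma_t$, $t\in[0,t_1]$, which ends at $\Gamma'$ and equals $\Gamma^{ae^t,0}$ for $t\in[0,1]$. Lift it to a family of parametrized curves $Y(t,\phi)$ in $\R^3\setminus\{0\}$, with $Y=(\cos\phi,\sin\phi,ae^t\cos2\phi)$ for $t\le1$ and $|Y|=1$ near $t_1$. Extend $Y$ slightly beyond $t_1$, and put $R=e^{t_1/\eps}$. The disk has three parts.

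\begin{enumerate}
\item The \emph{core} is the graph $z=\zeta(r)\cos2\phi$ over $r\le1$, in cylindrical coordinates. Here $\zeta(1)=a$, and $p=r\zeta'/\zeta$ is a smooth function on $(0,\infty)$ with $p=2$ near $0$, $p=1+\eps$ for $r\ge1$, and $-p(p-1)/2\le rp'\le0$.
\item The \emph{slow part} is $X=e^sY(\eps s,\phi)$, for $0\le s\le t_1/\eps$. For $s\le1/\eps$, it continues the graph of $\zeta(r)\cos2\phi=ar^{1+\eps}\cos 2\phi$.
\item In the \emph{collar} $R\le|X|\le2R$, the cross-section passes from $Y(\eps s,\cdot)$ to $\Gamma$, by a fixed cutoff function of $|X|/R$ followed by radial projection.
\end{enumerate}

The core is smooth at the origin, where $z$ is a multiple of $x^2-y^2$. For small $\eps$, each sphere centered at the origin cuts the disk in a simple curve, so the disk is embedded. After scaling by $1/(2R)$, the collar is as close to the cone as we wish in the $C^\infty$ topology. In particular $|K|\le\theta(2R)^{-2}$ in the collar.

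Write the disk as $X=\varrho\,\widetilde\Gamma(\varrho,\psi)$, where $\varrho=|X|$ and $\psi\in\R/2\pi\Z$ is proportional to arc length, counted from $\phi=0$. The vector $\varrho\,\partial_\varrho\widetilde\Gamma$ is at most a universal multiple of $a$ in the core. It is $O(\eps)$ in the slow part, and small in the collar. The length of $\widetilde\Gamma(\varrho,\cdot)$ is close to $2\pi$, since lengths increase from $\Gamma_0$ to $\Gamma'$. So the metric is uniformly close to $d\varrho^2+\varrho^2d\psi^2$, which proves Statement 1 of the theorem.

\begin{lemma}\label{lemmaCurvature}
On the graph over $r\le e^{1/\eps}$ we have $K\le0$, and $K\le-c\eps^2/|X|^2$ where $1\le r\le e^{1/\eps}$. On the whole slow part,
\[
K=-\frac{\eps k(\eps s,\phi)+O(\eps^2)}{|X|^2},
\]
where $k$ is the stretching of the path $\Gamma_t$.
\end{lemma}
\begin{proof}
The determinant of the Hessian of $\zeta(r)\cos2\phi$ is
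\[
\frac{\zeta^2}{r^4}\Big[\big(p(p-1)+rp'\big)(p-4)\cos^22\phi-4(p-1)^2\sin^22\phi\Big],
\]
which gives the first two claims.

For the last one, use $\bar s=\log|X|$ as a coordinate. Then $X=e^{\bar s}\,\Gamma^\eps(\eps\bar s,\cdot)$, where the path $\Gamma^\eps$ differs from the path $\Gamma_t$ by $O(\eps)$ in every $C^m$ norm. Parametrize its curves by $x$ so that $\partial_t\Gamma^\eps\perp\partial_x\Gamma^\eps$, and let $v=|\partial_x\Gamma^\eps|$. The metric is
\[
e^{2\bar s}\Big(\big(1+\eps^2|\partial_t\Gamma^\eps|^2\big)d\bar s^2+v^2dx^2\Big).
\]
Its curvature is $-e^{-2\bar s}(\eps\,\partial_tv/v+O(\eps^2))$, and $\partial_tv/v=k+O(\eps)$.
\end{proof}

Along a geodesic $X(\tau)$, we have $(|X|^2/2)''=1+\langle X,\mathbf n\rangle\,\mathrm{II}(X',X')$, where $\mathbf n$ is the unit normal. The last term vanishes on cones. It is at most a universal multiple of $a^2$ in the core, it is $O(\eps)$ in the slow part, and it is small in the collar. Hence every geodesic leaves the disk in both directions. If $\tau=0$ is the time at which $|X|$ reaches its minimum $\rho$, then
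\begin{equation}\label{eqConvex}
\rho^2+\tfrac12\tau^2\le|X|^2\le\rho^2+\tfrac32\tau^2 .
\end{equation}
The geodesic stays in $\{|X|\le R\}$ during a single interval $I$, possibly empty.

\begin{lemma}\label{lemmaHardy}
If $\eps$ is small enough, then for every geodesic and every $J\in H^1(I)$,
\[
\int_IKJ^2\le\theta\int_IJ'^2+\frac\theta{(2R)^2}\int_IJ^2 .
\]
\end{lemma}
\begin{proof}
Suppose that the inequality fails for a sequence of values $\eps\to0$ and of geodesics. After extraction, we are in one of the three cases below. We will use Hardy's inequality: if $V(\tau_0)=0$, then $\int_IV^2/(\tau-\tau_0)^2\le4\int_IV'^2$.

\paragraph{First case: $\rho/R$ stays away from $0$.} Then $K=O(\eps/R^2)$ on $I$, and the inequality holds.

\paragraph{Second case: $\rho/R\to0$ and $\rho\ge e^{1/(2\eps)}$.} We may assume that $\eps\log\rho\to t_*\in[1/2,t_1]$. By Lemma~\ref{lemmaCurvature} and~\eqref{eqConvex},
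\begin{equation}\label{eqBound}
|K|\le\frac{C\eps}{\rho^2+\tau^2}\quad\text{on }I .
\end{equation}
After scaling by $1/\rho$, the surface converges, on compact sets away from the origin, to the cone over $\Gamma_{t_*}$. The geodesic converges to a straight line of this cone, at distance $1$ from the vertex. Such a line projects onto an arc $A$ of $\Gamma_{t_*}$ of length exactly $\pi$, and the element of arc length on $A$ is $d\tau/|X|^2$. By dominated convergence,
\[
\frac\rho\eps\int_IK\,d\tau\longrightarrow-\int_Ak\,ds=-E(A)<0 .
\]
Thus $\int_IK\le-c\eps/\rho$. Write $J=J(0)+V$. From~\eqref{eqBound}, Hardy's inequality and the Cauchy--Schwarz inequality,
\[
\int_I|K|V^2\le C\eps\|V'\|_2^2,\qquad\int_I|K||V|\le C\eps\rho^{-1/2}\|V'\|_2 .
\]
Therefore
\[
\int_IKJ^2\le\Big(-c\eps+\frac{C\eps^2}\theta\Big)\frac{J(0)^2}\rho+\Big(\frac\theta2+C\eps\Big)\|J'\|_2^2,
\]
which is at most $\theta\|J'\|_2^2$ for small $\eps$.

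\paragraph{Third case: $\rho\le e^{1/(2\eps)}$.} Let $\rho_*=\max(\rho,1)$, and let $\tau_0$ minimize $J^2$ on $[3\rho_*,4\rho_*]$. On this interval $K\le-c\eps^2/\rho_*^2$, so the negative part of $K$ satisfies
\[
\int_IK_-J^2\ge c\eps^2e^{-1/(2\eps)}J(\tau_0)^2 .
\]
The positive part is at most $C\eps/|X|^2$. It is supported where $|X|\ge e^{1/\eps}$, and there $|\tau-\tau_0|\le C|X|$. Hardy's inequality gives
\[
\int_IK_+J^2\le C\eps e^{-1/\eps}J(\tau_0)^2+C\eps\|J'\|_2^2 .
\]
For small $\eps$, we again obtain $\int_IKJ^2\le\theta\|J'\|_2^2$.
\end{proof}

Adding the contribution of the collar and scaling by $1/(2R)$ gives Statement 2. Theorem~\ref{thmCone} is proved.

\section{Folding the surface}\label{sectFold}

We now work under the assumptions of Theorem~\ref{thmFold}, and construct a sequence $\Sigma_n$ of surfaces with flat vertices. After a homothety of ratio close to $1$, we may assume that $f_0^*\geu<g$.

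\subsection{The triangulation}

By a theorem of Colin de Verdi\`ere and Marin~\cite{CM}, $(M,g)$ has geodesic triangulations of arbitrarily small mesh with all angles in $[\pi/4,5\pi/12]$. Fix a very fine one, and call its triangles \emph{large}. Riemannian barycentric coordinates~\cite{Kar} identify each large triangle with the standard simplex of $\R^2$. These charts agree along the edges, and they are almost affine. So at each point $x$, the triangle with vertices $0,\partial_1,\partial_2$ in $(T_xM,g_x)$ is acute, with universal bounds on its angles.

On each large triangle, consider the following countable family of line fields, extended smoothly to a neighborhood. We take the fields of constant rational slope in the chart, and the three fields parallel to the segments which join the circumcenter of the above infinitesimal triangle to its vertices. These fields, like the angles, depend only on the conformal class of $g$.

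\begin{lemma}\label{lemmaGeneric}
After an arbitrarily $C^\infty$-small conformal change of $g$, every geodesic is tangent to each of these line fields at isolated times only.
\end{lemma}
\begin{proof}
Let $\kappa$ be the geodesic curvature of the leaves of one field. For the metric $e^{2u}g$ it becomes $e^{-u}(\kappa-\partial_\nu u)$, where $\nu$ is the unit normal to the leaves. The vanishing of this function together with its first two derivatives along the leaf is a condition of codimension $3$ on the $3$-jet of $u$. By Thom's transversality theorem, a generic $u$ avoids it at every point, for all the fields at once. If tangencies with a geodesic accumulated, the geodesic would have a contact of infinite order with a leaf, and the curvature of this leaf would vanish to infinite order.
\end{proof}

Since $\lambda_T$ depends continuously on the smooth metric, we may assume that $g$ has this property. In particular, a geodesic spends zero time on the edges of the large triangles.

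Divide each large triangle into $n^2$ \emph{small} triangles with the lattice $\frac1n\Z^2$ of its chart. Replace each small triangle by the Euclidean triangle whose side lengths are the $g$-distances between its vertices. We obtain an abstract polyhedral surface $\mathcal P_n$, made of uniformly acute triangles. The map $M\to\mathcal P_n$ which is affine on each small triangle has bi-Lipschitz constant tending to $1$.

Let $\alpha_v$ be $2\pi$ minus the total angle of $\mathcal P_n$ at a lattice vertex $v$. By a formula of Gauss, each angle of a small geodesic triangle exceeds the corresponding Euclidean angle by $\frac13K\cdot\text{area}+o(n^{-2})$. Hence $\alpha_v=O(n^{-2})$. Moreover, if $v$ tends to an interior point $x$ of a large triangle, then
\begin{equation}\label{eqDefect}
n^2\alpha_v\longrightarrow K(x)\,|\partial_1\wedge\partial_2|_{g_x}.
\end{equation}

\subsection{A polyhedral embedding}

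Fix a small $\delta>0$ and put $\eta=\sqrt{2\delta}$. The Nash--Kuiper theorem~\cite{Nash,Kuiper} provides a $C^1$ embedding, arbitrarily $C^0$-close to $f_0$, which is isometric for $(1-\delta)^2g$. Smoothing it, we fix a smooth embedding $f_1$, close to $f_0$, with $|df_1(\xi)|=(1-\delta+O(\delta^2))|\xi|_g$ for all $\xi$. In this subsection the implied constants are universal, and $n$ is large in terms of $f_1$ and $\delta$.

Let $O$ be the circumcenter of a triangle of $\mathcal P_n$. The segments joining $O$ to the three vertices will be called \emph{radial edges}. For each edge $ab$ of $\mathcal P_n$, with adjacent circumcenters $O$ and $O'$, we will choose a point $P$ of the segment $OO'$. The quadrilateral $aObO'$ is then cut into the four triangles $aOP$, $aPO'$, $bOP$, $bPO'$, which we call \emph{faces}.

\begin{lemma}\label{lemmaFold}
The points $P$ can be chosen so that $\mathcal P_n$ has an isometric embedding into $\R^3$ which is affine on each face and converges uniformly to $f_1$. The angles of the faces are bounded below, and so is the angle of the fold along each radial edge, uniformly in $n$.
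\end{lemma}
\begin{proof}
Send each lattice vertex $a$ to $f_1(a)$. A triangle of $\mathcal P_n$ with circumradius $R$ corresponds to a triangle of $\R^3$ with circumradius $\bar R=(1-\delta+O(\delta^2))R$. Send $O$ to the point $\widetilde O$ on the axis of the latter triangle, on the positive side, at height $\sqrt{R^2-\bar R^2}=\eta R(1+O(\delta))$. The radial edges then have the correct length.

Consider an edge $ab$ of length $\ell$. Let $m$ be the midpoint and $\Pi$ the bisecting plane of the segment $f_1(a)f_1(b)$. If $\bar\ell$ is the length of this segment, put
\[
h=\tfrac12\sqrt{\ell^2-\bar\ell^2}=\tfrac12\eta\ell(1+O(\delta)).
\]
Parametrize $OO'$ by the signed distance $s\in[-d,d']$ to $ab$. The points $\widetilde O$ and $\widetilde O'$ lie in $\Pi$, at distances $\sqrt{d^2+h^2}$ and $\sqrt{d'^2+h^2}$ from $m$. Measured on the positive side, the angle at $m$ between them is
\[
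\Theta=\pi-\eta\,(R/d+R'/d')+O(\eta^3).
\]

Given $p\in(0,d)$, map $OO'$ to $\Pi$ as follows. The distance to $m$ is $\sqrt{s^2+h^2}$. The polar angle, counted from $\widetilde O$ toward the positive side, starts at $0$. Its derivative is $-h/(s^2+h^2)$ for $s<-p$, and $h/(s^2+h^2)$ for $s>-p$. This is a unit speed path, made of two segments on lines at distance $h$ from $m$. Its distance to $f_1(a)$ and to $f_1(b)$ is $\sqrt{s^2+\ell^2/4}$, as in $\mathcal P_n$. Taking for $P$ the point $s=-p$, we get an isometric map of the four faces.

The path ends at $\widetilde O'$ if
\[
2\arctan\frac hp=\arctan\frac hd-\arctan\frac h{d'}+\pi-\Theta .
\]
The solution satisfies
\[
\frac\ell p=\frac{R+\ell/2}d+\frac{R'-\ell/2}{d'}+O(\delta).
\]
By uniform acuteness, $2R/\ell$ and $2R'/\ell$ stay above a constant greater than $1$. So $p/d$ stays in a compact subinterval of $(0,1)$, and the faces do not degenerate.

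Each vertex is sent within $O(\eta/n)$ of its image under $f_1$. On each face, the differential of our map therefore differs from $df_1$ by $O(\eta)$. For small $\delta$, the map is injective on balls of a radius independent of $n$. Since it converges uniformly to the embedding $f_1$, it is an embedding for large $n$.

Finally, let the radial edge $aO$ make the angles $\alpha_1$ and $\alpha_2$ with the two sides of its triangle. View the two adjacent faces as graphs over the plane of the corresponding triangle of $\R^3$. Up to relative errors $O(\eta)$, the plane of each face passes at height $\pm\eta\ell/2$ above the midpoint of the corresponding side, and $\ell/2=R\cos\alpha_i$. Across $aO$, the slopes of the two faces are thus
\[
\eta\,\frac{\pm1-\cos\alpha_1}{\sin\alpha_1}+O(\eta^2)\qquad\text{and}\qquad-\eta\,\frac{\pm1-\cos\alpha_2}{\sin\alpha_2}+O(\eta^2),
\]
with independent signs. The first fraction is $\tan\frac{\alpha_1}2$ or $-\cot\frac{\alpha_1}2$, and similarly for the second. Since the $\alpha_i$ stay in a compact subinterval of $(0,\pi/2)$, the two slopes differ by at least a constant times $\eta$.
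\end{proof}

The total angle at the new vertices $O$ and $P$ is exactly $2\pi$. From now on $\delta$ and $f_1$ are fixed, and constants may depend on them.

\subsection{Moving the curvature away from the vertices}

\paragraph{Rounding the edges.} Fix a smooth even function $\beta$ with $\beta(u)=|u|$ for $|u|\ge1$ and $\beta''>0$ on $(-1,1)$. Fix a smooth concave function $\psi$ on $[0,1]$ with $\psi(x)=\psi(1-x)$ and $\psi(x)=x$ near $0$.

Along an edge $e$ of length $\ell_e$, the polyhedron has an equation $z=q|y|$, $0\le x\le\ell_e$, with $q\ge0$. In the \emph{strip} $|y|\le W(x)$, replace it by
\[
z=qW(x)\,\beta\big(y/W(x)\big),\qquad W(x)=w_e\,\ell_e\,\psi(x/\ell_e).
\]
We take $w_e=\Lambda n^{-2}$ for the radial edges, with a large constant $\Lambda$, and $w_e=n^{-3}$ for the others. The new surface is conical near the ends of $e$. With $u=y/W$, its curvature is
\begin{equation}\label{eqStrip}
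K=\frac{q^2\,W''\,(\beta-u\beta')\,\beta''}{W\,(1+|\nabla z|^2)^2}\le0 .
\end{equation}
An integration by parts shows that
\[
c(q):=\int_{-1}^1\frac{q^2(\beta-u\beta')\beta''}{(1+q^2\beta'^2)^{3/2}}\,du=2\sqrt{1+q^2}-\int_{-1}^1\sqrt{1+q^2\beta'^2}\,du ,
\]
which is positive for $q>0$. Up to errors $o(n^{-2})$, the strip has total curvature $-2w_ec(q)$, and the total angle at each end of $e$ decreases by $w_ec(q)$. No angle increases. By Lemma~\ref{lemmaFold}, $c(q)$ is bounded below on the radial edges. So we can fix $\Lambda$ such that every vertex now has total angle at most $2\pi$. The defects are $O(n^{-2})$.

\paragraph{Adding ridges.} At each vertex $v$, select one face, with polar coordinates $(r,\phi)$, $0\le\phi\le\phi_v$. Replace a part of this face by the \emph{ridge}
\[
z=a_v\,r\,\chi(nr)\,b(\phi/\phi_v).
\]
Here $b\ne0$ is a fixed smooth function supported in $[1/3,2/3]$, and $\chi$ is a fixed cutoff function, equal to $1$ near $0$, with small support. The surface is still conical near $v$. The total angle at $v$ increases by
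\[
\frac{a_v^2}2\int_0^{\phi_v}\Big(\big(\partial_\phi\, b(\phi/\phi_v)\big)^2-b(\phi/\phi_v)^2\Big)d\phi+O(a_v^4).
\]
The integral is bounded below by Wirtinger's inequality, because $\phi_v$ stays away from $0$ and $\pi$. We choose the small number $a_v\ge0$ which makes the total angle exactly $2\pi$; then $a_v=O(1/n)$. The curvature of the ridge vanishes near $v$ and is $O(n^2a_v^2)=O(1)$. By the Gauss--Bonnet formula, its integral equals the angle added at $v$.

\medskip

Let $\Sigma_n$ be the resulting surface. For large $n$ the strips and ridges have disjoint interiors, and $\Sigma_n$ is embedded, being still a graph of small slope over $f_1(M)$. It is a surface with flat vertices, and its curvature satisfies
\begin{equation}\label{eqUpper}
K_n\le C .
\end{equation}
The construction involves some choices: which circumcenter is called $O$, and which face carries each ridge. In the interior of each large triangle, we make them invariant under the translations of the lattice.

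There are homeomorphisms $\mathcal P_n\to\Sigma_n$ with bi-Lipschitz constants tending to $1$, which move points by $o(1/n)$. On a ridge, use the vertical projection. Near an edge, match the sections $x=\mathrm{const}$ by arc length, and spread the discrepancy $O(W(x))$ over a width proportional to $\min(x,\ell_e-x)$. By composition, we get homeomorphisms $h_n\colon M\to\Sigma_n$ with bi-Lipschitz constants tending to $1$, which converge uniformly to $f_1$.

\section{The curvature along geodesics}\label{sectAverage}

Let $x$ be an interior point of a large triangle. Magnify $\Sigma_n$ by the factor $n$ around lattice vertices tending to $x$. The shapes of the faces, the slopes $q$ and the numbers $na_v$ converge, and their limits depend only on $g_x$, $df_1(x)$ and $K(x)$. We obtain the plane $(T_xM,g_x)$ with a $\Z^2$-periodic pattern, and $n^2$ times the curvature measure converges to a periodic measure
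\[
\mu_x=k_x\,dA-m_x\,ds .
\]
The continuous function $k_x$ is the uniform limit of the curvature $K_n$ of the ridges. The second term is carried by the radial edges. Its density $m_x\ge0$ is the limit of $-nW''c(q)$, and vanishes near their ends.

The angle removed by the strips was restored by the ridges, together with $\alpha_v$. So the mass of $\mu_x$ on a fundamental domain is $\lim n^2\alpha_v$. By~\eqref{eqDefect},
\begin{equation}\label{eqMean}
\text{the mean density of $\mu_x$ is $K(x)$.}
\end{equation}

\begin{lemma}\label{lemmaCrossing}
Assume that, in the magnified picture, geodesics $\gamma_n$ converge to a segment which crosses a radial edge at an interior point $y_0$, with angle $\vartheta\in(0,\pi)$. Then the contribution of the strip near $y_0$ to $n\int K_n(\gamma_n)\,dt$ is at most $-m_x(y_0)/\sin\vartheta+o(1)$.
\end{lemma}
\begin{proof}
Since $K_n\le0$ in the strip, it is enough to consider the first passage. Just before it, the geodesic is a straight segment in a face, so its angle with the edge tends to $\vartheta$. Use the coordinates $(x,y,z)$ of the strip. The acceleration of the geodesic in $\R^3$ is normal to the surface and is $O(1/W)$. The $x$-component of the unit normal is $O(w_e)$. So during a time $O(W)$, the velocity $\dot x$ changes by $O(w_e)$, and
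\[
\dot y^2\,(1+q^2\beta'^2)=\sin^2\vartheta+o(1).
\]
Hence the geodesic does cross the strip in a time $O(W)$, with
\[
dt=(1+o(1))\,\frac{W\sqrt{1+q^2\beta'^2}}{\sin\vartheta}\,|du| .
\]
Integrating~\eqref{eqStrip} gives $W''c(q)/\sin\vartheta+o(1/n)$.
\end{proof}

\begin{lemma}\label{lemmaAverage}
If geodesics $\gamma_n$ of $\Sigma_n$ converge to a geodesic $\gamma$ of $(M,g)$, and $\varphi\ge0$ is continuous with compact support, then
\[
\limsup\int K_n(\gamma_n)\,\varphi\le\int K(\gamma)\,\varphi .
\]
\end{lemma}
\begin{proof}
We may pass to subsequences. Seen in $M$, the paths $\gamma_n$ have speed at most $1+o(1)$, and they converge to a path of speed $1$. So their velocities, which converge weakly in local coordinates, converge strongly in $L^2_{\mathrm{loc}}$. After extraction, for almost every $t$ and every integer $L\geq1$,
\begin{equation}\label{eqStraight}
\frac nL\int_t^{t+L/n}|\gamma_n'(s)-\gamma'(t)|\,ds\longrightarrow0 .
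\end{equation}
By Lemma~\ref{lemmaGeneric}, for almost every $t$ the point $x=\gamma(t)$ is interior to a large triangle, and $\gamma'(t)$ has irrational slope and is transverse to the radial edges of the limit pattern.

Fix such a time $t$, and let $A_n(t)$ be the average of $K_n(\gamma_n)$ over $[t,t+L/n]$. By~\eqref{eqStraight}, the magnified arcs subconverge to segments of length $L$ and direction $\gamma'(t)$. The strips contribute nonpositive terms, so Lemma~\ref{lemmaCrossing} gives
\[
\limsup_nA_n(t)\le\sup_\sigma\frac1L\Big(\int_\sigma k_x-\sum\frac{m_x}{\sin\vartheta}\Big).
\]
Here $\sigma$ ranges over all such segments, and the sum is over the interior points of $\sigma$ which lie on radial edges.

Smear each radial edge over a short interval in the direction $\gamma'(t)$. Up to a bounded error, the expression in parentheses becomes the integral over $\sigma$ of a continuous periodic function. The mean of this function is the mean density of $\mu_x$. An irrational linear flow on a torus is uniquely ergodic. So~\eqref{eqMean} gives
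\[
\limsup_nA_n(t)\le K(\gamma(t))+\epsilon(t,L),\qquad\text{where }\lim_{L\to\infty}\epsilon(t,L)=0 .
\]

Let $C$ be as in~\eqref{eqUpper}. By Fubini's theorem,
\[
\int\big(C-K_n(\gamma_n)\big)\varphi\ge\int\big(C-A_n(t)\big)\inf_{[t,t+L/n]}\varphi\;dt ,
\]
and the integrands are nonnegative. We apply Fatou's lemma as $n\to\infty$, and again as $L\to\infty$. The lower limit of the left side is then at least $\int(C-K(\gamma))\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmFold}]
By~\eqref{eqUpper} and Lemma~\ref{lemmaAverage}, Lemma~\ref{lemmaSemi} applies with $k_n=K_n$ and $\theta_n=0$. Take $\Sigma=\Sigma_n$ and $h=h_n$ for large $n$.
\end{proof}

\section{End of the proof of Theorem~\ref{thmMain}}\label{sectEnd}

Let $\Sigma$ be given by Theorem~\ref{thmFold}, with a number $\eps'$ much smaller than $\eps$, and let $K_\Sigma$ be its curvature. Around its vertices, choose disjoint balls of radius less than $\eps'$ in which $\Sigma$ is a cone. Replace each cone by a scaled copy of the disk of Theorem~\ref{thmCone}, with parameter tending to $0$. We obtain smooth embedded surfaces $S_j$, and homeomorphisms $\Sigma\to S_j$ whose bi-Lipschitz constants tend to $1$. These are the identity outside the balls, and $K_\Sigma=0$ inside them.

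Sum Statement 2 of Theorem~\ref{thmCone} over the passages of a geodesic of $S_j$ through the balls. For compactly supported $J$, this gives
\[
\int K_jJ^2\le\theta_j\int J'^2+\int(K_\Sigma+\theta_j)J^2,\qquad\text{with }\theta_j\to0 .
\]
Since $K_\Sigma$ is continuous, Lemma~\ref{lemmaSemi} applies with $k_j=K_\Sigma+\theta_j$. For large $j$, the smooth surface $S=S_j$ therefore satisfies $\lambda_T(S)\ge\lambda_T(g)-2\eps'$. It is the image of a $(1+2\eps')$-bi-Lipschitz homeomorphism $h\colon(M,g)\to S$ with $\sup|h-f_0|\le3\eps'$.

It remains to replace $h$ by a diffeomorphism, which is standard~\cite{Kar}. Mollify $h$ at a scale where both $M$ and $S$ are almost Euclidean. By the Arzel\`a--Ascoli theorem, a $(1+2\eps')$-bi-Lipschitz map of a Euclidean unit disk is uniformly close to an isometry, with an error which tends to $0$ with $\eps'$. So the differential of the mollified map $f\colon M\to S$ is everywhere close to an isometry, and~\eqref{eqClose} holds if $\eps'$ is small enough. The map $f$ is a covering homotopic to the homeomorphism $h$, hence a diffeomorphism. Finally $\lambda_T(f^*\geu)=\lambda_T(S)$. Theorem~\ref{thmMain} is proved.

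\section{Anosov flows and injectivity radius}\label{sectApplications}

\begin{proof}[Proof of Theorem~\ref{thmAnosov}]
By Lemma~\ref{lemmaCriterion}, there is $c>0$ such that $\lambda_T(g)\ge c$ for all $T$. Choose $T$ with $\pi^2/T^2<c/2$, and apply Theorem~\ref{thmMain} with $\eps<c/2$. Then $\lambda_T(f^*\geu)>\pi^2/T^2$. By Lemma~\ref{lemmaCriterion} again, the geodesic flow of $f^*\geu$ is Anosov.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmInj}]
Let $0<T<\inj(g)$, so that $\lambda_T(g)>0$. Apply Theorem~\ref{thmMain} with $\eps\to0$. We get induced metrics $g_n$, converging uniformly to $g$, whose conjugate radii are at least $T$ for large $n$. Suppose that $\inj(g_n)<T$ for infinitely many $n$. These metrics then have closed geodesics of length less than $2T$. By Lemma~\ref{lemmaLimit}, their lengths stay away from $0$, and they subconverge to a closed geodesic of $g$ of length at most $2T$. This contradicts $T<\inj(g)$.

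For the last statement, take any embedding $f_0$ into the open unit ball, and let $g$ be a large multiple of $f_0^*\geu$.
\end{proof}

\end{document}
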